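\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\FT}{\mathcal F}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\inn}{inn}
\DeclareMathOperator{\sgn}{sgn}

\title[Young forms for permutation groups]{The inductive approach to the representation theory of permutation groups. Young forms and Fourier transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

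\begin{document}

\begin{abstract}
We extend the inductive construction of Young's orthogonal form from the symmetric groups and their double covers to all permutation groups. Every irreducible linear or projective representation of a permutation group of degree $n$ has an orthonormal basis in which the group acts by quantum circuits of size polynomial in $n$. We then show that the quantum Fourier transform on permutation groups is polynomially equivalent to finding canonical forms of strings. Hence it has circuits of quasipolynomial size, and circuits of polynomial size would solve the graph isomorphism problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we ask how far the inductive method in the representation theory of the symmetric groups can be carried, and we answer this question for the class of all permutation groups.

Okounkov and Vershik \cite{OV} recovered Young's orthogonal form from the chain $S_1\subset S_2\subset\cdots$. Vershik and Sergeev \cite{VS} adapted the method to $\Z_2$-graded algebras and applied it to the projective representations of $S_n$, whose orthogonal form is due to Nazarov \cite{N}. They proposed to treat the alternating groups and the other classical Weyl groups in the same spirit. Behind these examples lies a general question: which finite groups have an analog of Young's form?

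The question needs a precise meaning, since every representation has matrices. What distinguishes Young's form is that matrices of exponential order are given by a short rule. The basis vectors are named by short words, and each group element is a short product of operators that change these words locally. Such a product is called a quantum circuit. A stronger requirement is that the Fourier transform, which decomposes the regular representation in these bases, should also be a short product. For $S_n$ this is a theorem of Beals \cite{Be}.

We prove three results about an arbitrary subgroup $G\subset S_n$ with an arbitrary factor set.

\emph{Young's form always exists.} All irreducible projective representations of $G$ have orthonormal bases in which $G$ acts by circuits of size polynomial in $n$ (Theorem~\ref{young}).

\emph{The Fourier transform reduces to canonical forms.} It is computed by a circuit of polynomial size that may ask for the canonical form of a string under a permutation group on at most $2n$ points (Theorem~\ref{fourier}). With Babai's theorem \cite{B2}, this gives circuits of size $\exp((\log n)^{O(1)})$ for every permutation group (Corollary~\ref{quasi}).

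\emph{Canonical forms reduce to the Fourier transform.} This holds for every choice of bases (Theorem~\ref{converse}), so the two problems are polynomially equivalent. In particular, unless graph isomorphism has quantum circuits of polynomial size, there is an explicit family of finite groups without an efficient Fourier transform (Corollary~\ref{hard}).

Efficient Fourier transforms have so far been constructed family by family; see the survey in \cite{BP}, and \cite{BGO,RRZ} for recent bounds for $S_n$. Moore, Rockmore and Russell \cite{MRR} extended Beals' method to chains with small indices and multiplicities, and Jordan \cite{J} gave circuits for the representations of the symmetric and alternating groups. Clifford's theory \cite{Cl} was used for normal subgroups of prime index in \cite{PRB}. The closest work is the little group algorithm of Bruinsma, Posta, Stokvis, Grinko and Ozols \cite{BP}. It performs one step of Clifford's theory when the representations of the normal subgroup extend to their inertia groups and procedures for the orbits are supplied, and it is applied there to wreath products $F\wr S_n$. To our knowledge, no subexponential bound was known for general permutation groups, and we have not found the converse reduction in the literature.

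In a general group the representations do not extend, so each step produces a new factor set. This is why the projective theory of \cite{N,VS} is needed even for linear representations (Example~\ref{spin}). The main work is to iterate the step polynomially many times without losing control. We keep every quotient a permutation group of degree $n$. We compute the new factor set exactly and without recursive calls. Finally, we turn the action on the representations of the normal subgroup, which is affine for an abelian subgroup, into an action on strings.

Some qualifications should be stated at once. We use the classification of finite simple groups. Our circuits contain tables depending on $n$, and we do not estimate the time needed to prepare them. A nontrivial factor set is accessed through gates that evaluate it. The bounds are in terms of the degree, so they do not give circuits of size $(\log|G|)^{O(1)}$ for groups such as $SL_2(q)$ with large $q$.

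The paper is arranged as follows. The second section fixes the definitions. The third treats chains of groups with small indices. In the fourth we put the orthogonal form of the projective representations of $S_n$ into the shape we need and pass to the even part. The fifth section extends this to all simple groups and their automorphisms. The sixth contains the inductive step for twisted group algebras. The last section contains the main theorems.

\section{Main definitions}

The ground field is $\C$, and all representations are unitary. The word \emph{polynomial} means bounded by a fixed polynomial in $n$.

\begin{definition}
Let $Q$ be a finite group and $\alpha$ a \emph{factor set} on $Q$, i.e., a normalized $2$-cocycle whose values are roots of unity. The \emph{twisted group algebra} $A=\C^\alpha Q$ is the $Q$-graded algebra with orthonormal basis $u_x$, $x\in Q$, and product $u_xu_y=\alpha(x,y)u_{xy}$. Let $V_\rho$, of dimension $d_\rho$, be the space of $\rho\in\Irr A$. The \emph{Fourier transform} of $A$ is
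$$
\FT_A\colon A\to\bigoplus_\rho\End V_\rho,\qquad \FT_A(a)=\sum_\rho\sqrt{d_\rho/|Q|}\;\rho(a).
$$
\end{definition}

By the orthogonality relations, $\FT_A$ is unitary for the Hilbert--Schmidt norm. Representations and basis vectors will be named by binary words of polynomial length. A matrix unit of $\End V_\rho$ is named by the label of $\rho$, a row word and a column word.

\begin{definition}
A function on words is \emph{computable} if it is given by a Boolean circuit of polynomial size. A family of isometries $U_x$ between spaces spanned by words, depending on a word $x$, is \emph{efficient} if the map $\ket x\otimes v\mapsto\ket x\otimes U_xv$ can be approximated within $\varepsilon$ in operator norm by a circuit of one- and two-qubit gates of size polynomial in $n$ and $\log(1/\varepsilon)$. Auxiliary qubits start and end in the state $0$.
\end{definition}

The circuits depend only on $n$ and $\varepsilon$, and they may contain tables of polynomial size. We freely use the following standard facts \cite{NC}. A computable function can be written into an auxiliary register and erased later. A computable bijection with computable inverse is efficient. A block diagonal unitary matrix is efficient if its blocks have polynomial order and the block containing a given word can be computed, or read from a table, to the required precision. Products of polynomially many efficient operators are efficient, as are their inverses and complex conjugates.

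\begin{definition}
A \emph{Young form} of $A$ is a choice of labels for $\rho\in\Irr A$ and of orthonormal bases of the spaces $V_\rho$ with the following properties: $d_\rho$ is computable, membership in the set of basis words of $V_\rho$ is computable, and the operators $\rho(u_x)$ are efficient as a family in $(\rho,x)$.
\end{definition}

A subgroup of $S_n$ is given by a list of at most $n^2$ generators. The following are computable \cite{KaL,Ser}: its order, a stabilizer chain, membership, a straight-line program expressing an element in the generators, and the lexicographically least element of a coset. So are kernels and preimages for homomorphisms of permutation groups, the solvable radical, and, if the radical is trivial, the simple factors of the socle.

\begin{definition}
A \emph{canonization} is a function whose input is a list of generators of a group $Y\subset S_k$ and a string $x\colon\{1,\dots,k\}\to\{1,\dots,k\}$, on which $Y$ acts by permuting positions. Its output consists of

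1) a string $x^*\in Yx$ depending only on the list and on the orbit $Yx$;

2) an element of $Y$ carrying $x$ to $x^*$;

3) generators of the stabilizer of $x^*$, depending only on the list and $x^*$.

\noindent A \emph{canonization gate} evaluates one fixed function of this kind.
\end{definition}

Let $p\le n$ be a prime and $\omega=e^{2\pi i/p}$. On $\C^p$ put $\mathsf X\ket x=\ket{x+1}$ and $\mathsf Z\ket x=\omega^x\ket x$. A \emph{Pauli operator} on $(\C^p)^{\otimes s}$, where $s$ is polynomial, is a product of the $\mathsf X_j$, the $\mathsf Z_j$ and a root of unity. The \emph{Clifford gates} are $\mathsf X$, $\mathsf Z$, the Fourier matrix of $\Z/p$, the map $\ket{x,y}\mapsto\ket{x,x+y}$, and $\ket x\mapsto\omega^{x^2}\ket x$; for $p=2$ the last gate is $\ket x\mapsto i^{x}\ket x$. The next lemma is known.

\begin{lemma}\label{pauli}
{\rm1)} If two lists of Pauli operators are conjugate by a unitary operator, one can compute a product of Clifford gates that conjugates the first into the second.

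{\rm2)} If a product of polynomially many Clifford gates is a scalar, this scalar is a root of unity of order dividing $8p$, and it is computable exactly.
\end{lemma}

\begin{proof}
Modulo scalars, the Pauli operators form the symplectic space $\F_p^{2s}$. The two lists define an isometry between subspaces, which extends to a symplectic matrix by Witt's theorem. Gaussian elimination lifts this matrix to a product of Clifford gates \cite{HDM}. The remaining discrepancy is a character of the subspace, and conjugation by a Pauli operator removes it.

The gates have finite order and entries in $\mathbb Q(e^{2\pi i/8p})$. Taking determinants, we see that the scalar in 2) is a root of unity in this field. It equals the matrix entry $\bra0\cdot\ket0$, which is a power of $\sqrt p$ times an exponential sum of a quadratic polynomial over $\Z/p$ (over $\Z/4$ if $p=2$). Such sums are evaluated exactly in polynomial time \cite{CCLL}.
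\end{proof}

\section{Inductive families (chains) of groups}

Consider a chain
$$
1=\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_r
$$
whose length and indices are polynomial. Fix representatives $t_j$ of the left cosets of $\Gamma_{i-1}$ in $\Gamma_i$. We assume that multiplication and the factorization $g=t_jh$, $h\in\Gamma_{i-1}$, are computable. The branching graph has one edge $\sigma\to\rho$ for each occurrence of $\sigma\in\Irr\Gamma_{i-1}$ in $\rho\in\Irr\Gamma_i$. The following lemma is the method of Beals \cite{Be,MRR}.

\begin{lemma}\label{beals}
Suppose that the groups $\Gamma_i$ have Young forms, that the list of edges leaving a vertex is computable, and that there are efficient unitary $\Gamma_{i-1}$-isomorphisms
$R_\rho\colon V_\rho\to\bigoplus_{e\colon\sigma\to\rho}V_\sigma$.
Then the Fourier transform of $\Gamma_r$ is efficient.
\end{lemma}

\begin{proof}
Let $k=|\Gamma_i:\Gamma_{i-1}|$, and let $\iota_e\colon V_\sigma\to V_\rho$ be the components of $R_\rho^{-1}$. At most $k$ edges leave $\sigma$. Put
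$$
E_jv=\sum_{e\colon\sigma\to\rho}\sqrt{\frac{d_\rho}{k\,d_\sigma}}\;\ket e\otimes\rho(t_j)\iota_ev,\qquad v\in V_\sigma,\quad 1\le j\le k.
$$
We have $\rho(t_jh)=\sum_e\rho(t_j)\iota_e\sigma(h)\iota_e^*$. So if we apply $\overline{R_\rho}$ to the column word of $\FT_{\Gamma_i}(t_jh)$, we get the same vector as by applying $E_j$ to the row word of $\FT_{\Gamma_{i-1}}(h)$. Since both transforms are unitary, the $E_j$ are isometries with mutually orthogonal ranges. Each $E_j$ is efficient; let $U_j$ be a circuit for it.

Starting from $t_jh$, write $j$ into a counter and apply $\FT_{\Gamma_{i-1}}$ to $h$. It remains to send $\ket j\otimes v$ to $\ket0\otimes E_jv$. For each $j$ perform three operations. Apply $U_j^{-1}$ if the counter is $0$. Exchange the counter values $0$ and $j$ if the work space holds a basis word of $V_\sigma$ followed by zeros. Apply $U_j$ if the counter is $0$. Together they exchange $\ket j\otimes v$ with $\ket0\otimes E_jv$ and fix the orthogonal complement of these vectors. As the ranges are orthogonal, the product over all $j$ is the required map. An error $\varepsilon$ in $U_j$ causes an error $O(\varepsilon)$ in the exchange. The transform of $\Gamma_{i-1}$ is used once, so the total size is polynomial.
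\end{proof}

Call an element of $\Gamma_j$ \emph{local} if it commutes with $\Gamma_{j-2}$, where $\Gamma_{-1}=1$. For an automorphism $a$, we denote by $a\rho$ the class of $\rho\circ a^{-1}$. An \emph{intertwiner} for $a$ is a unitary map $I\colon V_\rho\to V_{a\rho}$ such that $I\rho(x)I^{-1}=(a\rho)(ax)$.

\begin{lemma}\label{local}
Suppose that each $\Gamma_i$ has polynomially many irreducible representations, and that each coset representative in $\Gamma_i$ is a product of polynomially many local elements of the groups $\Gamma_j$, $j\le i$. Then $\Gamma_r$ has a Young form with efficient Fourier transform. For any polynomial number of automorphisms preserving every $\Gamma_i$, any chosen intertwiners are efficient.
\end{lemma}

\begin{proof}
Choose orthonormal bases in all multiplicity spaces. Then $V_\rho$ has the Gelfand--Tsetlin basis indexed by paths, and $R_\rho$ reads off the last edge. The whole branching graph can be tabulated. A local element of $\Gamma_j$ changes only the two edges between levels $j-2$ and $j$. It acts by a matrix of order at most $|\Gamma_j:\Gamma_{j-2}|$ that depends only on the two end vertices. We tabulate these matrices for the local elements in the hypothesis. This gives Young forms, and Lemma~\ref{beals} applies.

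For an automorphism, choose intertwiners $I_\sigma$ at all lower levels as well. By Schur's lemma, $I_\rho=\bigoplus_\sigma C_{\sigma\rho}\otimes I_\sigma$, where the $C_{\sigma\rho}$ are unitary maps between multiplicity spaces. So $I_\rho$ applies a tabulated matrix to each edge of a path and renames the vertices.
\end{proof}

\section{Projective representations of the symmetric and alternating groups}

Let $m\le n$. The double cover $\tilde S_m$ is generated by a central involution $z$ and by $\tau_1,\dots,\tau_{m-1}$, with relations
$$
\tau_i^2=1,\qquad(\tau_i\tau_{i+1})^3=1,\qquad\tau_i\tau_j=z\tau_j\tau_i\quad(|i-j|>1).
$$
The coset representatives $\tau_i\tau_{i+1}\cdots\tau_{m-1}$ give a normal form, and multiplication in this form is computable. The group is $\Z_2$-graded by the sign. Its even part $\tilde S_m^+$ covers the alternating group $S_m^+$. Write $\rho'$ for the class of $\rho\otimes\sgn$. An \emph{associator} is a unitary map $J\colon V_\rho\to V_{\rho'}$ with $J\rho(g)=\sgn(g)\rho'(g)J$.

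\begin{proposition}\label{sym}
The group $\tilde S_m$ has a Young form with efficient Fourier transform, in which the associators are monomial matrices with computable entries.
\end{proposition}

\begin{proof}
We verify the hypotheses of Lemma~\ref{beals} for the chain $1\subset\tilde S_1\subset\dots\subset\tilde S_m$. If $z$ acts as $1$, we use Young's orthogonal form. Restriction removes the cell containing $m$. An associator sends a tableau to its transpose, multiplied by the sign of its row reading word.

Let $z$ act as $-1$. The orthogonal form is due to Nazarov \cite{N}; we derive the version we need from the following facts \cite{Se,N}, \cite[Section~6]{VS}. The odd Young--Jucys--Murphy elements $\pi_1=0,\pi_2,\dots,\pi_m$ are self-adjoint and pairwise anticommute. The element $\pi_j$ lies in the algebra of $\tilde S_j$, and
$$
\tau_i\pi_i+\pi_{i+1}\tau_i=1,\qquad\tau_i\pi_j=-\pi_j\tau_i\quad(j\ne i,i+1).
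$$
The joint spectrum of the $\pi_i^2$, over all modules, is in bijection with the standard shifted tableaux $T$ with $m$ cells. The eigenvalue of $\pi_i^2$ is $a_i=c_i(c_i+1)/2$, where $c_i\ge0$ is the content of the cell containing $i$.

Let $V_T$ be the joint eigenspace in a given module, and let $s_i=(i,i+1)$. The relations show that $F_i=\tau_i(\pi_i^2-\pi_{i+1}^2)+\pi_{i+1}-\pi_i$ satisfies $F_i\pi_j=-\pi_{s_i(j)}F_i$ for all $j$. On $V_T$ we have $a_i\ne a_{i+1}$ and
\begin{equation}\label{split}
\tau_i=\frac{\pi_i-\pi_{i+1}}{a_i-a_{i+1}}+\frac{F_i}{a_i-a_{i+1}}.
\end{equation}
The first term preserves $V_T$, and the second maps it into a different eigenspace. Since $\tau_i$ is unitary, the second term is $\beta$ times an isometry, where $\beta\ge0$ and
$$
\beta^2=1-\frac{a_i+a_{i+1}}{(a_i-a_{i+1})^2}
=\Bigl(1-\frac1{(c_i-c_{i+1})^2}\Bigr)\Bigl(1-\frac1{(c_i+c_{i+1}+1)^2}\Bigr).
$$
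Thus $\beta\ne0$ exactly when $s_iT$ is standard. In that case denote the isometry by $\Phi_i\colon V_T\to V_{s_iT}$. Since $\tau_i$ is self-adjoint, $\Phi_i^2=1$.

Suppose that $T$ and $gT$ are standard, and write $g=\pm\tau_{i_1}\cdots\tau_{i_l}$ with a reduced word. All intermediate tableaux are standard. When we expand this product by \eqref{split}, only one term ends in $V_{gT}$. So the component of $g$ from $V_T$ to $V_{gT}$ is a positive multiple of $\Phi_g=\pm\Phi_{i_1}\cdots\Phi_{i_l}$. Hence $\Phi_g$ does not depend on the word, and $\Phi_h\Phi_g=\Phi_{hg}$ whenever the three tableaux involved are standard.

Fix a strict partition $\lambda$, and let $T_\lambda$ be its tableau filled by rows. The normalized nonzero $\pi_i$ make $U=V_{T_\lambda}$ a module over the Clifford algebra $\mathcal C_\lambda$, whose generators $\xi_b$ are indexed by the off-diagonal cells $b$. Put $\xi_b=0$ for diagonal cells. Let $g_T$ be the element in normal form, without the factor $z$, such that $g_TT_\lambda=T$, and write $\ket{T,v}=\Phi_{g_T}v$. If $b$ is the cell of $i$ in $T$, then
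\begin{equation}\label{form}
\begin{aligned}
\pi_i\ket{T,v}&=\sgn(g_T)\sqrt{a_i}\,\ket{T,\xi_bv},\\
\tau_i\ket{T,v}&=\frac{\pi_i-\pi_{i+1}}{a_i-a_{i+1}}\ket{T,v}\pm\beta\,\ket{s_iT,v},
\end{aligned}
\end{equation}
where the sign is determined by $\tau_ig_T=\pm g_{s_iT}$.

So the sum $V(U)$ of the spaces $V_T$ of shape $\lambda$ is a module determined by $U$, and its submodules correspond to those of $U$. Replacing every $\xi_b$ by $-\xi_b$ corresponds to tensoring with the sign, through the map $\ket{T,v}\mapsto\sgn(g_T)\ket{T,v}$. The algebra $\mathcal C_\lambda$ has either one simple module, or two that are exchanged by this operation. Hence the irreducible representations are exactly the $V(U)$ with $U$ simple.

Realize the simple modules $U$ by Pauli operators with $p=2$; when there are two, let them differ by the sign of all generators. By \eqref{form}, $\tau_i$ is block diagonal with computable blocks of order at most $8$. The dimensions are given by the shifted hook formula. The associator is the map just described, followed if necessary by a Pauli operator anticommuting with all $\xi_b$. So it is monomial.

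It remains to construct $R_\rho$. Let $\nu=\lambda\setminus b$ be strict, and let $T_1$ be $T_\nu$ with $m$ placed in $b$. The tableaux with $m$ in $b$ span the $\tilde S_{m-1}$-module $V(V_{T_1})$. Since $\Phi_h\Phi_g=\Phi_{hg}$, the identification changes the basis vectors only by computable signs. The algebra $\mathcal C_\nu$ acts on $V_{T_1}$ by the Pauli operators $\sgn(g_{T_1})\xi_{b'}$, $b'\in\nu$. This module is either simple, of a type read off from the product of the generators, or the sum of the two simple modules. In the second case the standard form of the sum is given by the Pauli operators $\xi_{b'}\otimes\mathsf Z$. In both cases Lemma~\ref{pauli} gives an efficient isomorphism with the standard form. This also lists the edges of the branching graph.
\end{proof}

\begin{corollary}\label{alt}
For $m\ge2$, the group $\tilde S_m^+$ has a Young form with efficient Fourier transform. For $g\in\tilde S_m$ and $\psi\in\Irr\tilde S_m^+$, there are efficient intertwiners $I(g,\psi)$ for conjugation by $g$. They are multiplicative in $g$, and $I(g,\psi)=\psi(g)$ for even $g$.
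\end{corollary}

\begin{proof}
If $\rho\ne\rho'$, the two restrictions to $\tilde S_m^+$ are irreducible and equivalent, and we keep one of them. If $\rho=\rho'$, normalize $J$ so that $J^2=1$. Its two eigenspaces are the irreducible constituents of the restriction. Since $J$ is monomial, it is diagonalized by computable blocks of order at most $2$. In both cases let $I(g,\psi)$ be the restriction of $\rho(g)$ to $V_\psi$.

For even $g$, apply the Fourier transform of $\tilde S_m$. If $\rho\ne\rho'$, conjugation by $J$ makes the two blocks equal. A rotation of the label by $\pi/4$ then merges them into one block, multiplied by $\sqrt2$. If $\rho=\rho'$, the eigenbasis of $J$ splits the block into two blocks of half the order. The coefficients obtained are those of the transform of $\tilde S_m^+$.
\end{proof}

\section{Simple groups and their automorphisms}

Let $\Sigma$ be a nonabelian simple group whose minimal permutation degree $m(\Sigma)$ is at most $n$. Fix it as a transitive group of this degree, and let $\tilde\Sigma$ be its universal central extension. Automorphisms of $\Sigma$ lift uniquely to $\tilde\Sigma$; they are stored as the images of fixed generators.

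We use the following consequences of the classification. If $\Sigma$ is of Lie type, of untwisted rank $r$ over $\F_q$, then $q^r$ is polynomial \cite[\S\S5.2, 5.3]{KlL}. So there are polynomially many groups $\Sigma$, and their Schur multipliers have polynomial order \cite[\S5.1]{KlL}. Also,
\begin{equation}\label{out}
|\Out\Sigma|\le m(\Sigma).
\end{equation}
For $m(\Sigma)\ge10$ this follows from the bound $|\Out\Sigma|\le3\log_2m(\Sigma)$ of \cite[Lemma~7.7]{GMP}. In the remaining cases $|\Out\Sigma|\le4$.

\begin{proposition}\label{simple}
{\rm1)} Multiplication in $\tilde\Sigma$ is computable. There is a generating set consisting of commutators in which a straight-line program for any element is computable.

{\rm2)} The group $\tilde\Sigma$ has a Young form with efficient Fourier transform and computable central characters.

{\rm3)} For $a\in\Aut\Sigma$ and $\psi\in\Irr\tilde\Sigma$, the label $a\psi$ is computable, and there are efficient intertwiners $I(a,\psi)$ with $I(1,\psi)=1$. If $a$ is inner, then $I(a,\psi)=\psi(x)$ for a computable $x\in\tilde\Sigma$. The scalar $c$ in
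$$
I(a,b\psi)I(b,\psi)=c\,I(ab,\psi)
$$
is computable and satisfies $c^{|\Sigma|}=1$.

{\rm4)} For a nonabelian simple subgroup of $S_n$, an isomorphism with one of the groups $\Sigma$ is computable.
\end{proposition}

\begin{proof}
There are three kinds of groups: alternating groups of degree at least $8$, classical groups of rank $r>8$, and all the others. Groups of the third kind have polynomial order.

1) For the first kind, $\tilde\Sigma=\tilde S_m^+$. For the second, $\tilde\Sigma=\mathbf G^F$ with $\mathbf G$ simply connected. This is a matrix group of degree $2^{O(r)}$ over $\F_q$ or $\F_{q^2}$, and we store each element together with its image in $\Sigma$. For the third kind we use the multiplication table. The perfect group $\tilde\Sigma$ is generated by at most $\log_2|\tilde\Sigma|$ commutators. Every element has a straight-line program of length $O(\log^2|\tilde\Sigma|)$ in any generating set \cite{BS}, and we tabulate such programs for the central elements. For any other element, we find a program for its image in $\Sigma$ and correct it by a central element.

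2) For the first kind use Corollary~\ref{alt}. For the third kind use Lemma~\ref{local} with the chain $1\subset\tilde\Sigma$.

For the second kind, let $J_1$ be the connected subdiagram of the Dynkin diagram with five or six nodes that lies in the middle for type $A$, and at the special end for types $B,C,D$. Obtain $J_{i+1}$ by adding to $J_i$ its neighbors. Let $\mathbf G_J$ be the subgroup generated by the root subgroups of the nodes in $J$ and their opposites, and put $\Gamma_i=\mathbf G_{J_i}^F$. All indices in this chain are $q^{O(r)}$, and $\Gamma_i$ has at most $(6q)^r$ conjugacy classes \cite[Theorem~1]{LP}.

If $O\subset J_j\setminus J_{j-1}$ is an $F$-orbit of nodes, then no node of $O$ is adjacent to $J_{j-2}$. So the elements of $\mathbf G_O^F$ are local. By the Bruhat decomposition, every element of $\Gamma_i$ is a product of $r^{O(1)}$ elements of the groups $\mathbf G_O^F$ with $O\subset J_i$. Indeed, these groups generate the torus as a direct product of their own tori, and each root subgroup is conjugate to a simple one by a Weyl group element of length $O(r^2)$. Membership in $\Gamma_i$ is decided by finding a program for the image in $\Sigma$ and checking the remaining central element against a table. So the factorization into cosets is computable, and Lemma~\ref{local} applies.

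3) A permutation that induces a given automorphism of a transitive group is determined by the image of one point. Hence we can find such permutations and recognize inner automorphisms. For the first kind, $\Aut\Sigma=S_m$, and the assertion follows from Corollary~\ref{alt} with $c=\pm1$.

For the other kinds, fix representatives $o$ of $\Out\Sigma$, including $1$. For the second kind take products of diagonal, field and graph automorphisms \cite[Theorem~2.5.1]{GLS}; these preserve every $\Gamma_i$. Choose intertwiners $I_{o,\psi}$ of determinant $1$, with $I_{1,\psi}=1$. They are efficient by Lemma~\ref{local}. Write $a=\inn(x)\,o$ with a computable $x\in\tilde\Sigma$, equal to $1$ if $a=o$, and put $I(a,\psi)=(a\psi)(x)I_{o,\psi}$. If $b=\inn(y)\,o'$, then
$$
I(a,b\psi)I(b,\psi)=(ab\psi)\bigl(x\,o(y)\bigr)\,I_{o,o'\psi}I_{o',\psi}.
$$
The last two factors give a tabulated scalar times $I(oo',\psi)$. So $c$ is this scalar times a value of the central character at a computable element. Since $\tilde\Sigma$ is perfect, all the determinants equal $1$. Thus $c^{d_\psi}=1$, and $d_\psi$ divides $|\Sigma|$.

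4) Try all $\Sigma$ of the right order. For the third kind, try all images of a pair of generators. For the first two kinds, the Las Vegas algorithms of \cite{BLN} and \cite{KS} construct an isomorphism in time polynomial in the input length and in $m$ or $q$, respectively. The answer can be checked. After polynomially many repetitions, the probability of failure is less than the reciprocal of the number of inputs. So one choice of the random bits works for all inputs, and we tabulate it.
\end{proof}

\section{Modules over twisted group algebras}

Put $e=8\cdot n!$. To avoid nested descriptions of quotient groups, we present twisted group algebras as follows.

\begin{definition}
A \emph{datum} $D=(H,f,\alpha,\zeta)$ consists of a group $H\subset S_n$, a homomorphism $f\colon H\to S_n$ with kernel $K$, a factor set $\alpha$ on $H$ with $\alpha^e=1$, and a function $\zeta$ on $K$. We require that $u_k\mapsto\zeta(k)$ be a character of $\C^\alpha K$ invariant under conjugation by all $u_h$. The \emph{algebra of the datum} is
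$$
A=\C^\alpha H/\bigl(u_k-\zeta(k):k\in K\bigr).
$$
\end{definition}

This is a twisted group algebra of $H/K\cong f(H)$. As its basis we take the $u_h$ with $h$ least in its coset $hK$. Since $u_h^{n!}$ is a scalar of order dividing $e$, all roots of unity that occur below have order dividing $e^2$. They are stored exactly, as residues. In this section the circuits may evaluate $\alpha$. The function $\zeta$ is stored on generators of $K$. It can be evaluated anywhere by a straight-line program, because the elements $\zeta(k)^{-1}u_k$ form a group.

The idea of the next lemma is familiar in computational group theory; cf.\ \cite{EP,Ser}.

\begin{lemma}\label{layer}
For a nontrivial group $Q\subset S_n$, one can compute a nontrivial normal subgroup $N$ and a homomorphism $Q\to S_n$ with kernel $N$, such that one of the following holds.

{\rm(I)} $N\subset M=\prod M_i$, where the $M_i$ are regular elementary abelian $p$-groups on the parts of a partition of the $n$ points, and $Q$ permutes the $M_i$ by conjugation.

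{\rm(II)} $N=N_1\times\dots\times N_k$ with nonabelian simple $N_i$.
\end{lemma}

\begin{proof}
If the solvable radical is nontrivial, take a nontrivial elementary abelian normal subgroup. Let the $M_i$ be the groups that it induces on its orbits. Then $Q$ acts by conjugation on the disjoint union of the $M_i$, which has $n$ points. A regular abelian group is its own centralizer, so the kernel is $N=Q\cap M$.

Otherwise let $N$ be the socle; its centralizer is trivial. Let $\Xi$ be the set of isomorphisms $\Sigma_i\to N_i$, $1\le i\le k$, from the fixed copies of the simple groups, taken modulo inner automorphisms. The group $Q$ acts on $\Xi$ with kernel $N$, and the action is computable by Proposition~\ref{simple}. By \eqref{out}, $|\Xi|\le\sum m(N_i)$. This sum is the minimal degree of $N$ \cite[Theorem~3.1]{EP}, so it is at most $n$.
\end{proof}

Let $D$ be a datum with $f(H)\ne1$. Apply the lemma to $f(H)$, and put $L=f^{-1}(N)$. The elements $u_l$, $l\in L$, span a subalgebra $B\subset A$, which is a twisted group algebra of $N$. Let $a_h$ be the automorphism $b\mapsto u_hbu_h^{-1}$ of $B$. The map $h\mapsto a_h$ is a homomorphism, so $H$ acts on $\Irr B$.

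\begin{proposition}\label{normal}
{\rm1)} The algebra $B$ has a Young form with efficient Fourier transform.

{\rm2)} The label $h\psi$ is computable, and there are efficient intertwiners $I(h,\psi)$ for $a_h$, with $I(1,\psi)=1$.

{\rm3)} For $h,h'$ fixing $\psi$ and for $l\in L$, the scalars in
$$
I(h,\psi)I(h',\psi)=\gamma(h,h')I(hh',\psi),\qquad\psi(u_l)=\zeta'(l)I(l,\psi)
$$
are computable, and $\gamma^e=1$.

{\rm4)} Once the $a_h$ have been recorded for the generators of $H$, the computation of $h\psi$, $I$ and $\gamma$ makes no use of $\alpha$ or $\zeta$.

{\rm5)} With canonization gates on at most $2n$ points, one can compute from $\psi$ a distinguished point $\psi^*$ of its orbit, an element of $H$ carrying $\psi^*$ to $\psi$, and generators of the stabilizer of $\psi^*$. The point and the generators depend only on $D$ and the orbit.
\end{proposition}

\begin{proof}
\emph{Case} (I). Commutators of the $u_l$ define an alternating form on the $\F_p$-space $N$. Let $N_0$ be its radical. Choose a basis of $N_0$ and a symplectic basis of a complement. Lifting and rescaling, we obtain generators $C_1,\dots,C_t$ and $X_1,Z_1,\dots,X_s,Z_s$ of $B$. Their $p$th powers are $1$, we have $Z_iX_i=\omega X_iZ_i$, and all other pairs commute.

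The irreducible representations $\psi_c$, $c\in\F_p^t$, act on $(\C^p)^{\otimes s}$ by $X_i\mapsto\mathsf X_i$, $Z_i\mapsto\mathsf Z_i$, $C_j\mapsto\omega^{c_j}$. Each basis element of $B$ is a monomial up to a computable phase, and
$$
\FT_B(X^aZ^bC^k)=p^{-(s+t)/2}\sum_{c,x}\omega^{c\cdot k+b\cdot x}\,\ket c\otimes\ket{x+a}\bra x .
$$
This is an abelian Fourier transform followed by an addition, which proves 1).

Record $a_h$ by the images of the generators; each image is a monomial times a root of unity. Such records are multiplied and inverted using only the relations above. So $a_h$ can be found for any $h$ by a straight-line program, without $\alpha$ or $\zeta$. The images of the $C_j$ determine $h\psi$. Let $I(h,\psi)$ be the product of Clifford gates that Lemma~\ref{pauli} returns for the lists $\psi(X_i),\psi(Z_i)$ and $(h\psi)(a_hX_i),(h\psi)(a_hZ_i)$. If the lists coincide, take the empty product. The second part of Lemma~\ref{pauli} computes $\gamma$ and $\zeta'$. This proves 2)--4).

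To prove 5), write ${}^\vee$ for character groups. An irreducible representation of $B$ is determined by its character on the center, which is spanned by the lifts of $N_0$. The group $N_0^\vee$ acts simply transitively on these characters. Fix one of them, $\chi_0$. For $h\in f(H)$ write $h\chi_0=\kappa_h\chi_0$ with $\kappa_h\in N_0^\vee$. Then $\kappa_{hh'}=\kappa_h\cdot h\kappa_{h'}$, so
$$
\hat H=\{(v,h)\in M^\vee\rtimes f(H):\ v|_{N_0}=\kappa_h\}
$$
is a group. It is generated by the annihilator $N_0^\perp$ and by lifts of the generators of $f(H)$, all of which are found by linear algebra.

The group $\hat H$ acts on $M^\vee$ by $w\mapsto v\cdot hw$. The surjection $w\mapsto w|_{N_0}\chi_0$ is equivariant, and its fibers are the orbits of $N_0^\perp\subset\hat H$. Therefore the orbits of $\hat H$ on $M^\vee$ correspond to the orbits of $H$ on $\Irr B$, and stabilizers project onto stabilizers.

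Now $M^\vee=\prod M_i^\vee$, and $\hat H$ permutes the $n$ points of the disjoint union of the $M_i^\vee$. An element $w=(w_i)$ is determined by the subset $\{w_i\}$ of this union, and hence by a string. Add the original $n$ points, with a constant color, to make the action of $\hat H$ faithful. Canonize the string of any $w$ lying over $\psi$, project to $f(H)$, and pull back to $H$. This gives 5).

\smallskip
\emph{Case} (II). Fix isomorphisms $\Sigma_i\to N_i$ and put $\Gamma=\prod\tilde\Sigma_i$. The scalar multiples of the $u_l$ form a central extension of $N$. Since $\Gamma$ is the universal central extension of $N$, there is a unique homomorphism $\eta$ from $\Gamma$ to this group that covers the identity of $N$. Its value on a commutator is the commutator of arbitrary lifts. So $\eta$ is computable by part 1) of Proposition~\ref{simple}.

On the center of $\Gamma$, the map $\eta$ is a character $\kappa$. It identifies $B$ with the quotient of $\C\Gamma$ by the relations $z=\kappa(z)$. Thus $\Irr B$ consists of the products $\psi_1\otimes\dots\otimes\psi_k$ with central character $\kappa$. The transform $\FT_B$ is the isometry
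$$
\eta(x)\mapsto|Z(\Gamma)|^{-1/2}\sum_{z\in Z(\Gamma)}\kappa(z)^{-1}zx
$$
followed by $\FT_\Gamma$. Both maps are applied factor by factor, which proves 1).

By the uniqueness of $\eta$, the automorphism $a_h$ corresponds to the lift to $\Gamma$ of conjugation by $f(h)$. This lift permutes isomorphic factors and applies an automorphism to each. Let $I(h,\psi)$ be the tensor product of the intertwiners of Proposition~\ref{simple}, followed by the permutation of the factors. Then $\gamma$ is a product of the scalars $c$ of that proposition. For $l\in L$ we have $I(l,\psi)=\psi(\eta(x))$ with a computable $x$, and comparing $\eta(x)$ with $u_l$ gives $\zeta'(l)$. This proves 2)--4).

A point of the set $\Xi$ of Lemma~\ref{layer} is represented by an isomorphism $\Sigma_i\to N_i$. The pullback of $\psi$ along its lift is a multiple of one irreducible representation of $\tilde\Sigma_i$. Color the point by the name of $\Sigma_i$ and the label of this representation. The coloring determines $\psi$ and is equivariant. The set of colors that occur is constant on an orbit, so we may replace each color by its rank in this set. Adding the original $n$ points as before and canonizing, we obtain 5).
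\end{proof}

Let $\psi$ be a distinguished point and $H'\supset L$ its stabilizer. Put $P(h)=I(h,\psi)$ and $\alpha'=\alpha/\gamma$ on $H'$. Let $f'$ be the restriction of $f$ to $H'$ followed by the homomorphism of Lemma~\ref{layer}. Its kernel is $L$.

\begin{lemma}
$D'=(H',f',\alpha',\zeta')$ is a datum.
\end{lemma}

\begin{proof}
Write $u'_h$ for the basis of $\C^{\alpha'}H'$. The map $u_h\mapsto P(h)\otimes u'_h$ is multiplicative. The equality $\psi(u_l)=\zeta'(l)P(l)$ shows that $u'_l\mapsto\zeta'(l)$ is a character. Let $l_1=hlh^{-1}$, and write $u_hu_lu_h^{-1}=s\,u_{l_1}$ and $P(h)P(l)P(h)^{-1}=tP(l_1)$. Then $u'_hu'_l(u'_h)^{-1}=(s/t)u'_{l_1}$. Conjugating $\psi(u_l)=\zeta'(l)P(l)$ by $P(h)$ gives $s\zeta'(l_1)=t\zeta'(l)$. This is the required invariance.
\end{proof}

Let $A'_\psi$ be the algebra of $D'$. The formula $\Theta(u_h)=P(h)\otimes u'_h$ defines a homomorphism from the subalgebra of $A$ spanned by the $u_h$, $h\in H'$, to $\End V_\psi\otimes A'_\psi$. It sends $b\in B$ to $\psi(b)\otimes1$.

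Let $R$ be the set of least elements of the left cosets of $H'$ in $H$. For $\rho'\in\Irr A'_\psi$, consider the induced representation $\rho=(\psi,\rho')$ of $A$ on $\C R\otimes V_\psi\otimes V_{\rho'}$. If $u_gu_r=s\,u_{r'}u_h$ with $r,r'\in R$ and $h\in H'$, then
\begin{equation}\label{induced}
\rho(u_g)\bigl(\ket r\otimes v\otimes v'\bigr)=s\,\ket{r'}\otimes P(h)v\otimes\rho'(u'_h)v'.
\end{equation}
The first assertion of the next proposition is Clifford's correspondence.

\begin{proposition}\label{step}
The representations $(\psi,\rho')$ form a complete list of the irreducible representations of $A$, without repetition. There is a unitary operator
$$
W\colon A\to\bigoplus_\psi\End(\C R\otimes V_\psi)\otimes A'_\psi,
$$
efficient with canonization gates, such that $\FT_A=\bigl(\bigoplus_\psi1\otimes\FT_{A'_\psi}\bigr)W$.
\end{proposition}

\begin{proof}
A basis vector of $A$ equals, up to a computable phase, a product $u_tu_l$, where $t$ is least in its coset $tL$ and $u_l$ is a basis vector of $B$. This identifies $A$ with $\C[H/L]\otimes B$. We define $W$ in three steps.

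First apply $\FT_B$. The result is
$$
\ket t\otimes\sum_{\varphi\in\Irr B}\sqrt{d_\varphi/|N|}\;\ket\varphi\otimes\varphi(u_l).
$$

Next replace $\varphi$ by the pair $(\psi,r)$, where $\psi$ is distinguished, $r\in R$ and $r\psi=\varphi$. We also append the generators of $H'$ to $\psi$. By Proposition~\ref{normal}, this is a bijection computable in both directions. Conjugate the matrix by $I(r,\psi)^{-1}$. It becomes $\psi(u_r^{-1}u_lu_r)$.

Finally write $u_tu_r=s\,u_{r'}u_h$ with $r'\in R$ and $h\in H'$. Multiply the matrix on the left by $sP(h)$, and replace $\ket t$ by $\ket{r'}\otimes u'_h$. For fixed $(\psi,r)$, the map $t\mapsto(r',hL)$ is a bijection $H/L\to R\times H'/L$, computable in both directions. Also, $u'_h$ is a basis vector of $A'_\psi$ up to a computable phase.

Each step is efficient and unitary. Since $s\,u_h\cdot u_r^{-1}u_lu_r=u_{r'}^{-1}u_tu_lu_r$, we obtain
$$
Wu_g=\sum_\psi\sqrt{d_\psi/|N|}\;\sum_{r\in R}\ket{r'}\bra r\otimes\Theta(u_{r'}^{-1}u_gu_r),
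\qquad gr\in r'H'.
$$
By \eqref{induced}, applying $\FT_{A'_\psi}$ turns this into the sum of the matrices $\rho(u_g)$. The square of the coefficient of $\rho(u_g)$ is
$$
\frac{d_\psi}{|N|}\cdot\frac{d_{\rho'}}{|H':L|}=\frac{|H:H'|\,d_\psi d_{\rho'}}{|H:K|}=\frac{d_\rho}{\dim A}.
$$
The composite map is bijective, so $\bigoplus\rho$ is an isomorphism of $A$ onto $\bigoplus\End V_\rho$. Both assertions follow.
\end{proof}

\section{Projective representations of permutation groups}

Let $G\subset S_n$. Every class in $H^2(G,\C^\times)$ contains a factor set $\alpha$ with $\alpha^{n!}=1$. Fix such an $\alpha$, and allow the circuits to contain gates evaluating it. For linear representations no such gates are needed. The list of generators of $G$ is part of the input, so one circuit serves all groups of degree $n$.

Start with the datum $D_0=(G,\mathrm{id},\alpha,1)$ and iterate the construction of the previous section. At step $j$ we choose a distinguished point $\psi_j$ and obtain a datum $D_j=(H_j,f_j,\alpha_j,\zeta_j)$ with kernel $K_j$. The dimension $|H_j:K_j|$ drops by a factor of at least $2$ at each step. So after $k\le\log_2n!$ steps we reach $H_k=K_k$, and the algebra is $\C$. Thus we obtain two nested chains
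$$
1=K_0\subset K_1\subset\dots\subset K_k=H_k\subset\dots\subset H_1\subset H_0=G.
$$
By Proposition~\ref{step}, the irreducible representations of $\C^\alpha G$ correspond to the resulting sequences $(\psi_1,\dots,\psi_k)$. As the \emph{label} of a representation we take this sequence together with the generators of the $H_j$. Its basis words are the sequences
\begin{equation}\label{words}
(r_1,v_1,\dots,r_k,v_k),
\end{equation}
where $r_j$ is the least element of a left coset of $H_j$ in $H_{j-1}$, and $v_j$ is a basis word of $V_{\psi_j}$. These sequences take the place of Young tableaux.

\begin{lemma}\label{cost}
The datum $D_j$, including the functions $\alpha_j$ and $\zeta_j$, is computable from the first $j$ terms of the label without canonization gates. The polynomial bound does not depend on $j$.
\end{lemma}

\begin{proof}
For each $i\le j$ we store the generators of $H_i$ and $K_i$, the values of $f_i$ and $\zeta_i$ on them, and the records of the automorphisms $a_h$ used at step $i$. We also store the generators of $B$ or the isomorphisms $\Sigma\to N_1,\dots$ chosen at that step. Each item has size bounded by a fixed polynomial. We have
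$$
\alpha_j=\alpha\,\gamma_1^{-1}\cdots\gamma_j^{-1}\quad\text{on }H_j.
$$
By part 4) of Proposition~\ref{normal}, each $\gamma_i$ is evaluated from the records of step $i$ alone. So a value of $\alpha_j$ costs one value of $\alpha$ and $j$ independent computations of fixed polynomial size. A value of $\zeta_j$ costs polynomially many values of $\alpha_j$. The items of step $j+1$ are found from polynomially many values of $\alpha_j$ and $\zeta_j$. Hence the costs of the steps add.
\end{proof}

\begin{thm}[Young's form for permutation groups]\label{young}
For every $G\subset S_n$ and every factor set $\alpha$ as above, the bases \eqref{words} constitute a Young form of $\C^\alpha G$. Thus a circuit of size polynomial in $n$ and $\log(1/\varepsilon)$, without canonization gates, applies $\rho(u_g)$ with error at most $\varepsilon$ when it is given $G$, the label of $\rho$, and $g$.
\end{thm}

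\begin{proof}
The dimension of $\rho$ is $\prod_j|H_{j-1}:H_j|\,d_{\psi_j}$, and the words \eqref{words} are easily recognized. Put $g_0=g$. Using Lemma~\ref{cost}, compute successively
$$
u_{g_{j-1}}u_{r_j}=s_j\,u_{r_j'}u_{g_j}\quad\text{in }\C^{\alpha_{j-1}}H_{j-1},\qquad g_j\in H_j.
$$
By \eqref{induced}, $\rho(u_g)$ applies $I(g_j,\psi_j)$ to $v_j$ for every $j$, multiplies by $s_1\cdots s_k\zeta_k(g_k)$, and replaces $(r_j)$ by $(r'_j)$. This replacement is a bijection, whose inverse is the same procedure for $g^{-1}$. So all three operations are efficient.
\end{proof}

The theorem covers in particular all projective representations of the alternating groups and of the classical Weyl groups. The following example shows why the algebras of \cite{VS} cannot be avoided in the linear theory.

\begin{example}\label{spin}
For $1\le i<j\le m$, take a dihedral group of order $8$ generated by two involutions indexed by $i$ and $j$, in its regular action. In the product of these groups, let $x_i$ be the product of all the involutions indexed by $i$. The group $G=\langle x_1,\dots,x_m\rangle\rtimes S_m$ has degree $4m(m-1)$. Setting all commutators $[x_i,x_j]$ equal to $-1$ maps $\C G$ onto the semidirect product of the Clifford algebra and $S_m$. This is the graded tensor product of the Clifford algebra and the twisted group algebra of $S_m$ \cite{VS}. So the linear representations of $G$ involve all projective representations of $S_m$.
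\end{example}

For $G=S_n$ and linear representations, the following corollary is known \cite{BCG,IS}.

\begin{corollary}
Let $\rho_1,\rho_2,\rho_3$ be irreducible projective representations of $G\subset S_n$ with factor sets $\alpha_1,\alpha_2,\alpha_1\alpha_2$, given by their labels. The multiplicity of $\rho_3$ in $\rho_1\otimes\rho_2$ is the rank of a projection that can be measured by a circuit of polynomial size. In particular, its positivity has quantum proofs of polynomial size.
\end{corollary}

\begin{proof}
The projection is the average of the linear representation $\rho_1\otimes\rho_2\otimes\overline{\rho_3}$ over $G$. A stabilizer chain identifies $G$ with a product of intervals, so the uniform superposition over $G$ can be prepared efficiently. Prepare it, apply the representation controlled by the group element, undo the preparation, and test whether that register is zero.
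\end{proof}

\begin{thm}[Fourier transform for permutation groups]\label{fourier}
In the bases \eqref{words}, the Fourier transform of $\C^\alpha G$ is efficient with canonization gates on at most $2n$ points.
\end{thm}

\begin{proof}
Apply the operators $W$ of Proposition~\ref{step} one after another, at most $\log_2n!$ times. The operator of step $j+1$ is controlled by the first $j$ terms of the label. It acts on the register holding an element of the algebra of $D_j$, and it does nothing if this algebra is $\C$. It produces the next term of the label and the next pair $(r,v)$ of both the row word and the column word. The datum $D_j$ is computed by Lemma~\ref{cost} before the step and erased after it. By Proposition~\ref{step}, the product of these operators is the Fourier transform.
\end{proof}

Babai proved that canonical forms of strings under a permutation group on $k$ points are computable in time $\exp((\log k)^{O(1)})$ \cite{B2}. The same bound holds for the set of elements carrying one string to another, and so for stabilizers \cite{B1}. This gives a canonization in our sense. We use these results only in the following corollary.

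\begin{corollary}\label{quasi}
The Fourier transform of every permutation group of degree $n$, and of each of its twisted group algebras, is computed with error at most $\varepsilon$ by a circuit of size
$$
\exp\bigl((\log n)^{O(1)}\bigr)\cdot\bigl(\log(1/\varepsilon)\bigr)^{O(1)}.
$$
\end{corollary}

It remains to show that canonization is not an artifact of our choice of bases.

\begin{thm}\label{converse}
The following statements are equivalent.

{\rm1)} For some choice of labels and bases, the Fourier transform of $\C G$ is efficient as a family in the list of generators of $G\subset S_n$.

{\rm2)} The same holds for all twisted group algebras $\C^\alpha G$, with gates for $\alpha$.

{\rm3)} Some canonization is computed with bounded error by quantum circuits of polynomial size.
\end{thm}

\begin{proof}
A function computed with bounded error can be used as a gate with exponentially small error, at polynomial cost \cite{BBBV}. So 3) implies 2) by Theorem~\ref{fourier}. Clearly 2) implies 1).

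Assume 1), and let $Y\subset S_k$. Put $E=(\Z/k)^k$. The group $G=E\rtimes Y$ acts on $k^2$ points, and a string $x$ defines a character $\chi_x$ of $E$. The unit vector
$$
v_x=|G|^{-1/2}\sum_{a\in E,\ y\in Y}\chi_x(a)^{-1}\,ay\ \in\C G
$$
is obtained from the uniform superposition by a computable phase. We have $av_x=\chi_x(a)v_x$ and $yv_x=v_{yx}$. So the left ideal generated by $v_x$ is a sum of distinct characters of $E$, which are permuted transitively by $Y$. It is therefore irreducible, and its class both determines and is determined by the orbit $Yx$. The vector $\FT(v_x)$ lies in the block of this class. Measuring the label gives a complete invariant of the orbit $Yx$. By repetition we make the probability of error exponentially small.

We pass from invariants to canonical forms as Gurevich \cite{Gu} did for graphs. Let $Y_i$ be the pointwise stabilizer of $1,\dots,i$ in $Y$, with generators computed from the given list. At step $i$, write $Y_{i-1}$ as a union of at most $k$ cosets $Y_it$. Replace the current string $x$ by a string $tx$ whose invariant for $Y_i$ is least. By induction, the $Y_i$-orbit of the result depends only on the original $Y$-orbit. Since $Y_k=1$, the final string $x^*$ is canonical, and the product of the chosen $t$ carries $x$ to $x^*$.

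Finally, a coset $Y_it$ meets the stabilizer of $x^*$ exactly when $tx^*$ and $x^*$ have the same invariant for $Y_i$. In that case, canonizing both strings under $Y_i$ gives an element of the intersection. These elements, taken for all $i$ and $t$, generate the stabilizer. This proves 3).
\end{proof}

The first part of this argument needs only one group for each size of the problem, and this group need not have small degree. In the next statement the group elements are written in the natural way, as pairs.

\begin{corollary}\label{hard}
Suppose that, for some labels and bases, the groups
$$
(\Z/2)^{\binom m2}\rtimes S_m
$$
have Fourier transforms of size $(\log|G|)^{O(1)}$ and error at most $1/10$. Then graph isomorphism has bounded-error quantum circuits of polynomial size. The same hypothesis for the groups $(\F_2^m\otimes\F_2^m\otimes\F_2^m)\rtimes GL_m(\F_2)^3$ gives such circuits for the isomorphism of $3$-tensors over $\F_2$.
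\end{corollary}

\begin{proof}
The characters of the abelian normal subgroup are the graphs in the first case and the trilinear forms in the second. The orbits are the isomorphism classes. In both cases the vector $v_x$ can be prepared efficiently, and the label of $\FT(v_x)$ is a complete invariant of the orbit.
\end{proof}

\end{document}
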